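\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\gL}{\Lambda}
\newcommand{\gl}{\lambda}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\rf}{{\rm f}}
\newcommand{\rw}{{\rm w}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}

\title{Slab percolation for the Potts and random cluster models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Pisztora's conjecture: for the random cluster model with any cluster
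weight $q\ge1$, in any dimension $d\ge3$, the slab percolation threshold equals
the critical point. The threshold of the slab of thickness $L$ exceeds the
critical point by at most $C(\log\log L)^2/\log L$.
\end{abstract}

\maketitle

\section{Introduction}

Outside the perturbative regime, much of what is known about the ordered phase
of a lattice model comes from coarse graining. One divides the lattice into
large blocks and shows that they behave like the sites of a model at very low
temperature. For this, a block has to be well connected with high probability
whatever the configuration around it. The definition of the critical point
gives much less, namely an infinite cluster in infinite volume. In a dependent
model, the connections of this cluster could a priori be sustained from far
away and be lost in a box with free boundary conditions.

Percolation in slabs is the hypothesis which bridges this gap. It goes back to
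Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR}. For Bernoulli
percolation, Grimmett and Marstrand \cite{GM}, building on \cite{BGN}, proved
that it holds throughout the supercritical phase. Pisztora \cite{Pi} derived
from it a coarse graining for the random cluster model with cluster weight
$q\ge1$, and conjectured that it holds for every $p>p_c$. His coarse graining
underlies the theory of phase coexistence in Potts models \cite{CePi}.

Bodineau \cite{Bo} proved the conjecture for $q=2$, that is for the Ising model,
and Severo \cite{Se} found a shorter proof. The corresponding statement has
since been obtained for the $\varphi^4$ model \cite{GPPS} and for general
real-valued spins with a sign symmetry \cite{GKPPS}. All these works start from
the positivity of the surface tension, proved as in Lebowitz and Pfister
\cite{LP} by a correlation inequality which is not available for other values
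of $q$. The general case has remained open (see e.g.\ \cite{HK}), even for the
three-state Potts model.

In this paper we prove the conjecture for every real $q\ge1$, with a rate of
convergence for the slab thresholds. The surface tension is not used, and its
positivity is obtained as a consequence. We control the boundary conditions by
a resampling procedure in which the bond intensity is drawn at random from a
small interval. Connections are then extended without any dynamic
renormalization. The argument is outlined in Subsection \ref{sub:heur}.

\section{Notation and Result}

\subsection{The random cluster measure}
\label{sub:FK}

Fix $d\ge3$ and $q\ge1$. We write $|x|$ for the sup norm,
$\gL_n=\{-n,\dots,n\}^d$, $\gL_n(x)=x+\gL_n$ and $S^{+r}=S+\gL_r$. For a finite
set $\gL\subset\bbZ^d$, let $\partial\gL$ be the set of sites of $\gL$ with a
neighbor outside $\gL$, and let $\bbE_\gL$ be the set of nearest neighbor bonds
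with both endpoints in $\gL$.

A boundary condition is a partition $\xi$ of $\partial\gL$. Its number of
classes is $|\xi|$, and $\xi\le\xi'$ means that $\xi'$ is coarser than $\xi$. The
extreme cases are the free ($\rf$) and wired ($\rw$) boundary conditions. For
$\go\in\{0,1\}^{\bbE_\gL}$, let $|\go|$ be the number of open bonds, and let
$c^\xi(\go)$ be the number of clusters once the sites of each class of $\xi$ are
identified. The random cluster measure is
\[
\Phi^{p,\xi}_\gL(\go)=\frac1{Z^{p,\xi}_\gL}
\Big(\frac p{1-p}\Big)^{|\go|}q^{c^\xi(\go)} .
\]
The same symbol denotes expectation, and the subscript $\gL_n$ is shortened to
$n$. The event $\{S\lra U\}$ means that a path of open bonds, possibly empty,
joins $S$ to $U$. We set $\theta(p)=\lim_n\Phi^{p,\rw}_n(0\lra\partial\gL_n)$
and $p_c=\inf\{p:\theta(p)>0\}\in(0,1)$.

The following facts \cite{G} are used freely.
\begin{itemize}
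\item The measures satisfy the FKG inequality and are stochastically increasing
in $p$ and $\xi$. Ordered measures admit a monotone coupling.
\item Given the bonds outside $\bbE_{\gL'}$, where $\gL'\subset\gL$, the law in
$\gL'$ is the random cluster measure with the induced boundary condition. In
particular, free measures increase and wired measures decrease with the domain.
\item Given all the other bonds, a bond is open with a probability in $[p/q,p]$
(finite energy).
\item For any function $F$,
\begin{equation}
\label{eq:der}
\frac{d}{dp}\Phi^{p,\xi}_\gL(F)=\frac1{p(1-p)}\sum_{e\in\bbE_\gL}\Cov(F,\go_e).
\end{equation}
\end{itemize}
Unless stated otherwise, $c$ and $C$ are positive constants which depend only on
$d$ and $q$ and may change from line to line. Let $I=[p_c,(1+p_c)/2]$.

We also need three published results. The first two are due to Duminil-Copin,
Raoufi and Tassion \cite[Theorems 1.2 and 1.1]{DRT}. For $p>p_c$ close to $p_c$,
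\begin{equation}
\label{eq:mf}
\theta(p)\ge c\,(p-p_c).
\end{equation}
Next, let $\Phi=\Phi^{p,\xi}_\gL$ and let $A$ be an increasing event. Suppose
that an algorithm reveals bonds one at a time until it has determined whether
$A$ occurs, and that it reveals $e$ with probability $\pi_e$. Then the OSSS
inequality holds:
\begin{equation}
\label{eq:osss}
\Phi(A)\big(1-\Phi(A)\big)\le\sum_e\pi_e\Cov(1_A,\go_e).
\end{equation}
The third is the sharp threshold theorem of Graham and Grimmett
\cite[Theorem 5.1]{GG}. For $p\in I$ and any nontrivial increasing event $A$,
\begin{equation}
\label{eq:gg}
\frac d{dp}\Phi(A)\ge c\,\Phi(A)\big(1-\Phi(A)\big)
\log\frac{c}{\max_e\Cov(1_A,\go_e)} .
\end{equation}
It is stated there with the conditional influences
$\Cov(1_A,\go_e)/\operatorname{Var}(\go_e)$, and by finite energy
$\operatorname{Var}(\go_e)\ge c$ on $I$.

\subsection{The slab percolation threshold}

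Let $\cS_{L,M}=\{-L,\dots,L\}^{d-2}\times\{-M,\dots,M\}^2$. As in \cite{Bo}, we
define
\[
\hat p_c(L)=\inf\Big\{p:\ \liminf_{M\to\infty}\ \inf_{x\in\cS_{L,M}}
\Phi^{p,\rf}_{\cS_{L,M}}(0\lra x)>0\Big\},
\qquad \hat p_c=\lim_{L\to\infty}\hat p_c(L).
\]
Comparison of boundary conditions gives $\hat p_c(L)\ge p_c$. In \cite{Bo} the
bonds leaving the slab are included as well, which can only lower
$\hat p_c(L)$.

\begin{thm}
\label{thm:main}
For every $d\ge3$ and every real $q\ge1$, one has $\hat p_c=p_c$. More
precisely, there is $C=C(d,q)$ such that for all $L$ large enough,
\[
p_c\le\hat p_c(L)\le p_c+C\,\frac{(\log\log L)^2}{\log L}.
\]
\end{thm}

For integer $q\ge2$, this says that below its critical temperature the
$q$-state Potts model has long-range order in all thick enough slabs with free
boundary conditions. To our knowledge the rate is new also for $q=1$ and $q=2$.
For Bernoulli percolation, Duminil-Copin, Kozma and Tassion \cite{DKT} bounded
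the shift of the critical point in a slab by $C/\sqrt{\log L}$.

The proof also shows that the surface tension is positive, even with free
boundary conditions.

\begin{cor}
\label{cor:ST}
Let $d\ge3$, $q\ge1$, $p>p_c$ and $a>0$. There are $L\ge1$ and $\tau>0$ such
that the following holds for all large $M$. If $h=\lfloor aM\rfloor$ and
$\mathcal R=\{-M,\dots,M\}^{d-1}\times\{-h-L,\dots,h+L\}$, then
\[
\Phi^{p,\rf}_{\mathcal R}\big(\{x_d=-h\}\nlra\{x_d=h\}\big)\le\exp(-\tau M^{d-1}).
\]
\end{cor}

The set $\Theta_q$ of \cite{Bo}, which is defined by this estimate, therefore
contains $(p_c,1]$ for every $q\ge1$.

In all results proved under the hypothesis $p>\hat p_c$, such as those of
\cite{Pi,CePi}, that hypothesis can now be replaced by $p>p_c$. Some of them
also assume that the free and wired measures have the same percolation
probability. This can fail for at most countably many values of $p$ \cite{G},
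and we do not exclude these values. We also make no claim at $p=p_c$, and the
true rate in Theorem \ref{thm:main} is expected to be a power of $L$.

\subsection{Heuristics and scheme of the proof}
\label{sub:heur}

Wiring together two boundary sites changes the partition function by a factor
at most $q$. Therefore, on average over $p$ in an interval of length $\gep$, it
opens only $O(1/\gep)$ additional bonds in the whole box. If the clusters are
short, few of these bonds affect the boundary condition seen by a smaller box.
The influence of the boundary then contracts as one moves inwards. A wired box
percolates when $p>p_c$, so the clusters of a free box cannot all be short
(Theorem \ref{thm:free}).

This first bound is only polynomial in the size $N$ of the box. In the rest of
Section \ref{sec:cross} we increase $p$ slightly and deduce two stronger
statements. A site is connected to distance $N/(\log N)^4$ with probability at
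least $(\log N)^{-2}$, and long clusters which come close to each other
coincide.

It remains to concatenate about $(\log N)^4$ such connections. This cannot be
done by exploring clusters as in \cite{GM}, because each explored cluster
creates a new free boundary. In Section \ref{sec:first} we use instead an
elementary gluing inequality, which doubles the length of a connection but
lowers its probability. After each doubling, the sharp threshold theorem
restores the probability for a very small increase of $p$. The outcome is a
finite size criterion with free boundary conditions, and Section
\ref{sec:second} concludes with a Peierls argument.

\medskip

Several ingredients have precedents. Lemma \ref{lem:cost} is the usual free
energy argument for uniqueness at almost every $p$ (see \cite{G}). The
contraction is in the spirit of the Dobrushin--Shlosman criterion \cite{DS},
and induced partitions are also compared in \cite{GKPPS}. Proposition
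\ref{pro:osss} follows the use of \eqref{eq:osss} in \cite{DRT}. Proposition
\ref{pro:uniq} is a dependent version of the two-arms estimates of
\cite{AKN,Ce}. Combining such estimates with a sharp threshold theorem goes back
to \cite{DKT}, and the alternation with a gluing step resembles the snowballing
of Easo and Hutchcroft \cite{EH}. Lemma \ref{lem:glue} is a weak form of the
inequality conjectured by Kozma and Nitzan \cite{KN}. For a source reduced to
one site, that inequality was recently proved without any loss for all $q\ge1$
\cite{JLS,Jo}. We do not use this result, since a logarithmic loss is harmless
here and allows a proof of a few lines.

Two other works are close in purpose. Duminil-Copin and Tassion \cite{DT} used
the infrared bound to prove convergence of the Potts critical points for
periodic slabs with at least three infinite directions. This does not give the
free boundary conditions needed in \cite{Pi}. Diskin, Easo, Radhakrishnan,
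Sudakov and Tassion \cite{DERST} gave a new proof of the Grimmett--Marstrand
theorem, by an exploration which relies on independence.

\section{Crossing clusters}
\label{sec:cross}

From now on $N$ is a large integer, and we set
\begin{gather*}
\gl=\log N,\qquad \gep=C_*\frac{(\log\gl)^2}{\gl},\qquad
p_j=p_c+j\gep\quad(1\le j\le7),\\
m=\lfloor N/\gl^4\rfloor,\qquad R=\lfloor N^{1/(d+1)}\rfloor,\qquad
\rho=\lfloor R^{1/(20d^2)}\rfloor .
\end{gather*}
The constant $C_*=C_*(d,q)$ is fixed in Subsection \ref{sub:double}, and the
other constants do not depend on it. All statements involving these parameters
are meant for $N$ large enough. Note that $\gep\to0$, $\gep\gl\to\infty$ and
$\log\rho\ge c\gl$.

\subsection{Boundary condition estimates}

\begin{lem}
\label{lem:cost}
If $\xi\le\xi'$ are boundary conditions on $\gL$, then
\[
\int_0^1\Big(\Phi^{p,\xi'}_\gL(|\go|)-\Phi^{p,\xi}_\gL(|\go|)\Big)\,dp
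\le(|\xi|-|\xi'|)\log q .
\]
\end{lem}

\begin{proof}
Since $0\le c^\xi-c^{\xi'}\le|\xi|-|\xi'|$, the function
$F(p)=\log(Z^{p,\xi}_\gL/Z^{p,\xi'}_\gL)$ takes its values in
$[0,(|\xi|-|\xi'|)\log q]$. The integrand is nonnegative and equals
$-p(1-p)F'(p)$, so it is at most $-F'(p)$.
\end{proof}

For a bond $e$ containing the origin, let
\[
\Delta_\ell(p)=\Phi^{p,\rw}_\ell(\go_e)-\Phi^{p,\rf}_\ell(\go_e).
\]

\begin{cor}
\label{cor:mix}
For $\ell\ge2$, with a constant $C_d$ depending only on $d$,
\begin{equation}
\label{eq:mix1}
\int_0^1\Delta_\ell(p)\,dp\le\frac{C_d\log q}{\ell}.
\end{equation}
If an event $A$ depends only on the bonds of $\gL_r(z)$ and
$\gL\supset\gL_{r+\ell}(z)$, then for every $\xi$,
\begin{equation}
\label{eq:mix2}
\big|\Phi^{p,\xi}_\gL(A)-\Phi^{p,\rf}_{\gL_{r+\ell}(z)}(A)\big|
\le|\bbE_{\gL_r}|\,\Delta_\ell(p).
\end{equation}
\end{cor}

\begin{proof}
Let $k=\lfloor\ell/2\rfloor$. Then $\gL_k\subset\gL_\ell(v)$ for every
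$v\in\gL_k$, so each bond of $\gL_k$ contributes at least $\Delta_\ell$ to
$\Phi^{p,\rw}_k(|\go|)-\Phi^{p,\rf}_k(|\go|)$. Lemma \ref{lem:cost} gives
$|\bbE_{\gL_k}|\int\Delta_\ell\le|\partial\gL_k|\log q$, which is
\eqref{eq:mix1}. The two measures in \eqref{eq:mix2} are ordered on
$\gL_{r+\ell}(z)$. In a monotone coupling, they differ on a given bond of
$\gL_r(z)$ with probability at most $\Delta_\ell$.
\end{proof}

\subsection{Crossing clusters in a free box}

The next result is the only one which uses $p>p_c$ directly.

\begin{thm}
\label{thm:free}
If $M\le N$ and $1\le n\le M/\gl^2$, then
\[
\Phi^{p_2,\rf}_M(0\lra\partial\gL_n)\ge M^{-d-1}.
\]
\end{thm}

\begin{proof}
Call this probability $\vartheta$, and note that $M\ge\gl^2$. Set
\[
M'=\lfloor M/2\rfloor,\quad K=\gep^{-1}\log q,\quad J=\lceil4K\rceil+1,\quad
T=\lceil(d+2)\log_2M\rceil .
\]
Since $K=o(\gl)$ and $T\le C\gl$, we have $(JT+1)n\le M'$ and
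$K|\partial\gL_{M'}|\le M^d$.

\medskip\noindent
{\bf Step 1.} We first define the resampling. Take independent variables
$t_1,\dots,t_T$, uniform on $\{1,\dots,J\}$, and $s_0,\dots,s_T$, uniform on
$[p_1,p_2]$. We call them the schedule. Let $k_0=M'$ and $k_j=k_{j-1}-nt_j$, so
that $k_T\ge n$.

We update two configurations $\go^\rf\le\go^\rw$ on $\gL_{M'}$. The first has
free boundary conditions and starts with all bonds closed. The second has wired
boundary conditions and starts with all bonds open. At time $j=0,\dots,T$, they
induce boundary conditions $\xi^\rf_j\le\xi^\rw_j$ on $\gL_{k_j}$. We resample
them in $\gL_{k_j}$ according to a monotone coupling of
$\Phi^{s_j,\xi^\rf_j}_{k_j}$ and $\Phi^{s_j,\xi^\rw_j}_{k_j}$. The joint law
and expectation are denoted by $\mathbf P$ and $\mathbf E$.

An update is monotone in the configuration and in the intensity. With
intensity $p$, it preserves $\Phi^{p,\rf}_{M'}$ in the free case and
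$\Phi^{p,\rw}_{M'}$ in the wired case. Since $p_1\le s_j\le p_2$, induction
shows that conditionally on the schedule, at all times,
\begin{equation}
\label{eq:dom}
\text{law}(\go^\rf)\preceq\Phi^{p_2,\rf}_{M'},\qquad
\text{law}(\go^\rw)\succeq\Phi^{p_1,\rw}_{M'} .
\end{equation}
For $x\in\gL_{M'}$ we have $\gL_{M'}\subset\gL_M(x)$. Hence, given the schedule,
$x$ is connected to $\partial\gL_n(x)$ in $\go^\rf$ with probability at most
$\vartheta$.

\medskip\noindent
{\bf Step 2.} Let $r_j=|\xi^\rf_j|-|\xi^\rw_j|$, and let $D_j$ be the number of
bonds of $\gL_{k_j}$ on which the two configurations differ after update $j$.
The intensity $s_j$ is independent of $(k_j,\xi^\rf_j,\xi^\rw_j)$, so Lemma
\ref{lem:cost} gives
\begin{equation}
\label{eq:Dr}
\mathbf E D_j\le K\,\mathbf E r_j .
\end{equation}

We now bound $r_{j+1}$ in terms of $D_j$. Consider the configurations after
update $j$, and write $k=k_{j+1}$. Let $D'$ be the number of bonds of the shell
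$\bbE_{\gL_{k+n}}\setminus\bbE_{\gL_k}$ on which they differ. The $J$ possible
shells are disjoint subsets of $\bbE_{\gL_{k_j}}$, and $t_{j+1}$ is independent
of $k_j$ and of the configurations. Thus $\mathbf ED'\le\mathbf ED_j/J$.

Each class of $\xi^\rf_{j+1}$ is the trace on $\partial\gL_k$ of a cluster of
the restriction of $\go^\rf$ to the bonds outside $\bbE_{\gL_k}$. Suppose that
this cluster does not reach $\partial\gL_{k+n}$ and touches none of the $D'$
bonds. Then it is also a cluster of the same restriction of $\go^\rw$, and it
avoids $\partial\gL_{M'}$. Its trace is therefore a class of $\xi^\rw_{j+1}$ as
well. Counting the other classes, we get
\[
r_{j+1}\le2D'+\#\big\{x\in\partial\gL_k:\ x\lra\partial\gL_n(x)
\text{ in }\go^\rf\big\}.
\]
By Step 1, \eqref{eq:Dr} and the choice of $J$,
\[
\mathbf Er_{j+1}\le\tfrac12\mathbf Er_j+|\partial\gL_{M'}|\,\vartheta .
\]
Since $r_0\le|\partial\gL_{M'}|$, it follows that
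$\mathbf Er_T\le|\partial\gL_{M'}|(2^{-T}+2\vartheta)$.

\medskip\noindent
{\bf Step 3.} After the last update, the two configurations agree in $\gL_n$
unless $D_T\ge1$. By \eqref{eq:dom} and \eqref{eq:Dr},
\begin{align*}
\theta(p_1)&\le\mathbf P(0\lra\partial\gL_n\text{ in }\go^\rw)
\le\vartheta+\mathbf ED_T\\
&\le\vartheta+M^d(2^{-T}+2\vartheta)\le3M^d\vartheta+M^{-2}.
\end{align*}
On the other hand, \eqref{eq:mf} gives $\theta(p_1)\ge c\gep\ge1/\gl\ge4/M$.
Hence $\vartheta\ge M^{-d-1}$.
\end{proof}

\begin{cor}
\label{cor:poly}
For all $x,y\in\gL_\rho$, one has
$\Phi^{p_2,\rf}_{\rho^2}(x\lra y)\ge\rho^{-8d^2}$.
\end{cor}

\begin{proof}
Let $M=\lfloor\rho^2/2\rfloor$. Consider first two sites $v$ and
$v'=v+2n\vec e_i$ of $\gL_\rho$, with $1\le n\le\rho$. By Theorem
\ref{thm:free} and symmetry, there is $z\in\partial\gL_n$ with $z_i=n$ and
\[
\Phi^{p_2,\rf}_M(0\lra z)\ge M^{-d-1}/|\partial\gL_n|\ge\rho^{-3d-2}.
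\]
The reflection which exchanges $v$ and $v'$ fixes $v+z$, and the boxes
$\gL_M(v)$ and $\gL_M(v')$ lie in $\gL_{\rho^2}$. So the FKG inequality gives
$\Phi^{p_2,\rf}_{\rho^2}(v\lra v')\ge\rho^{-6d-4}$. One goes from $x$ to $y$ by
at most $d$ such moves and $d$ single bonds. By FKG again, the probability is
at least $\rho^{-6d^2-4d}(p_c/q)^d\ge\rho^{-8d^2}$.
\end{proof}

At the price of a slightly shorter distance, the polynomial bound of Theorem
\ref{thm:free} becomes logarithmic.

\begin{pro}
\label{pro:osss}
One has $\Phi^{p_3,\rf}_N(0\lra\partial\gL_m)\ge\gl^{-2}$.
\end{pro}

\begin{proof}
Let $M=\lfloor N/2\rfloor$ and $n=\lfloor M/\gl^2\rfloor$, and set
\[
P(p)=\Phi^{p,\rf}_M(0\lra\partial\gL_n),\qquad
\vartheta_j=\Phi^{p_3,\rf}_N(0\lra\partial\gL_j),\qquad
\Sigma=\sum_{j=0}^n\vartheta_j .
\]
For $1\le k\le n$, the event $\{0\lra\partial\gL_n\}$ is determined by exploring
the clusters of $\partial\gL_k$ in $\gL_n$. A bond is revealed only if one of
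its endpoints $v$ is connected to $\partial\gL_k$. For $p\le p_3$, this has
probability at most $\vartheta_{|k-|v||}$, because $\gL_M\subset\gL_N(v)$.
Averaged over $k$, the probability of revealing a given bond is thus at most
$4\Sigma/n$. By \eqref{eq:osss} and \eqref{eq:der},
\[
\frac d{dp}\log\frac{P}{1-P}\ge\frac n\Sigma\qquad\text{on }[p_2,p_3].
\]
Theorem \ref{thm:free} gives $P(p_2)\ge N^{-d-1}$, and finite energy gives
$1-P(p_3)\ge c$. Integrating, we obtain $\gep n/\Sigma\le C\gl$. As
$\gep\gl\to\infty$, this implies $\Sigma\ge4n/\gl^2$. Finally
$\Sigma\le m+n\vartheta_m$ and $m\le3n/\gl^2$, so $\vartheta_m\ge\gl^{-2}$.
\end{proof}

\subsection{Local uniqueness}

Let $\cT_z$ be the event that the restriction of $\go$ to $\gL_{2R}(z)$ has two
distinct clusters which both meet $\gL_\rho(z)$ and $\partial\gL_{2R}(z)$. Set
\[
u(p)=\max_\xi\Phi^{p,\xi}_N(\cT_0).
\]

\begin{pro}
\label{pro:uniq}
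Every interval of length $\gep$ in $[p_2,1)$ contains a value $p$ such that
$u(p)\le R^{-1/3}$.
\end{pro}

\begin{proof}
Let $p\ge p_2$ and $\Phi=\Phi^{p,\rf}_N$. Let $X$ be the number of clusters of
the restriction of $\go$ to $\gL_R$ which meet $\partial\gL_R$. This is a
non-increasing function of $\go$.

Fix $z$ with $|z|\le R/2$ and two sites $x,y\in\gL_\rho(z)$. Let $B_{xy}$ be the
event that $x$ and $y$ belong to two distinct clusters counted by $X$. Let $A$
be the event that they are connected inside $Q=\gL_{\rho^2}(z)\subset\gL_R$. By
Corollary \ref{cor:poly}, $\Phi(A)\ge\rho^{-8d^2}$.

By the FKG inequality, there is a coupling $\go\le\go'$ of $\Phi$ and
$\Phi(\,\cdot\,|A)$. If $\go\in B_{xy}$, then two clusters counted by $X(\go)$
are merged in $\go'$, so $X(\go')\le X(\go)-1$. Therefore
\[
\Phi(B_{xy})\le\Phi(X)-\Phi(X|A)=\frac{\Cov(-X,1_A)}{\Phi(A)}
\le\rho^{8d^2}\sum_{e\in\bbE_Q}\Cov(-X,\go_e).
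\]
The last step is the FKG inequality for the non-decreasing functions $-X$ and
$\sum_{e\in\bbE_Q}\go_e-1_A$.

Since $\gL_R\subset\gL_{2R-1}(z)$, the event $\cT_z$ implies one of the events
$B_{xy}$. We sum over $x,y$ and $z$. Each bond belongs to at most
$|\gL_{\rho^2}|$ of the boxes $Q$, and
$|\gL_\rho|^2|\gL_{\rho^2}|\rho^{8d^2}\le\rho^{10d^2}\le R^{1/2}$. By
\eqref{eq:der},
\[
\sum_{|z|\le R/2}\Phi(\cT_z)\le-R^{1/2}\frac d{dp}\Phi(X).
\]
Two applications of \eqref{eq:mix2} with $\ell=\lfloor N/2\rfloor$ show that
$u(p)\le\Phi(\cT_z)+CR^d\Delta_\ell(p)$ for each of these $z$. We average over
$z$ and integrate, using $0\le X\le CR^{d-1}$ and \eqref{eq:mix1}:
\[
\int_{p_2}^1u(p)\,dp\le CR^{-1/2}+CR^d/N\le CR^{-1/2}.
\]
The right-hand side is smaller than $\gep R^{-1/3}$.
\end{proof}

\begin{cor}
\label{cor:short}
If $|x-y|\le\rho$, then $\Phi^{p_4,\rf}_{\gL_{2N}(x)}(x\lra y)\ge\gl^{-5}$.
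\end{cor}

\begin{proof}
Take $x=0$, and choose $p\in[p_3,p_4]$ with $u(p)\le R^{-1/3}$. Since
$m>2R+\rho$, Proposition \ref{pro:osss} and the FKG inequality show that $0$ and
$y$ are both connected to $\partial\gL_{2R}$ with $\Phi^{p,\rf}_{2N}$-probability
at least $\gl^{-4}$. They are then connected to each other unless $\cT_0$
occurs, and $\gl^{-4}-R^{-1/3}\ge\gl^{-5}$.
\end{proof}

\section{Long connections: first renormalization step}
\label{sec:first}

The goal of this section is the following finite size criterion.

\begin{thm}
\label{thm:block}
For a suitable choice of $C_*$ and every $x\in\gL_N$,
\[
\Phi^{p_6,\rf}_{4N}\big(\gL_\rho(x)\nlra\gL_\rho\big)\le1/\gl .
\]
\end{thm}

It follows from Lemma \ref{lem:glue} and Proposition \ref{pro:boost}, which are
proved in the next two subsections.

\subsection{Gluing}

\begin{lem}
\label{lem:glue}
Let $\Phi=\Phi^{p,\rf}_\gL$, let $O,A,B$ be nonempty subsets of $\gL$, and let
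$\kappa=\min_{a\in A}\Phi(a\lra B)$. Then
\[
\Phi(O\lra B)\ge\frac{\kappa}{2+2\log(2|A|)}\,\Phi(O\lra A).
\]
\end{lem}

\begin{proof}
We may assume $\kappa>0$. For $A'\subset A$, let $h(A')=\Phi(O\lra A')$. Let
$\cC$ be the set of sites connected to $B$. On the event
$\{O\lra A',\ O\nlra B\}$, the set $O$ is connected to $A'\setminus\cC$ in
$\gL\setminus\cC$. Given $\cC$, the configuration in $\gL\setminus\cC$ has the
free measure of that set, which is dominated by $\Phi$. Hence, with
$\mathbf E$ the expectation over $\cC$,
\[
h(A')\le\Phi(O\lra B)+\mathbf E\,h(A'\setminus\cC).
\]
We iterate this inequality with independent copies $\cC_1,\dots,\cC_k$ of $\cC$:
\[
h(A)\le k\,\Phi(O\lra B)+\mathbf E\,h\big(A\setminus(\cC_1\cup\dots\cup\cC_k)\big).
\]
The remaining set is nonempty with probability at most $|A|e^{-\kappa k}$, and
$h(\emptyset)=0$. For $k=\lceil\kappa^{-1}\log(2|A|)\rceil$, the last term is
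therefore at most $h(A)/2$. This gives $\Phi(O\lra B)\ge h(A)/(2k)$.
\end{proof}

We will only use sets $A\subset\gL_{4N}$, for which the lemma implies
\begin{equation}
\label{eq:glue}
\Phi(O\lra B)\ge\gl^{-2}\,\Phi(O\lra A)\,\min_{a\in A}\Phi(a\lra B).
\end{equation}

\subsection{Sharp threshold}

\begin{pro}
\label{pro:boost}
There is $c_0=c_0(d,q)>0$ with the following property. For all $M$, all
nonempty sets $S,U\subset\gL_M$, and all $p,p+\delta\in I$ with
$\delta\ge1/\gl$,
\[
\Phi^{p+\delta,\rf}_{M+\rho}\big(S^{+\rho}\nlra U^{+\rho}\big)
\le\frac{\exp(-c_0\delta\gl)}{\Phi^{p,\rf}_M(S\lra U)} .
\]
\end{pro}

To apply \eqref{eq:gg}, we need a bound on the influence of a bond. For $q>1$,
let $\gamma_\ell(p)=\frac q{q-1}\Delta_\ell(p)$. For $q=1$, let $\gamma_\ell(p)$
be the limit of this expression as $q\downarrow1$. It exists because
$\Delta_\ell$ is smooth in $q$ and vanishes at $q=1$. By \eqref{eq:mix1}, and
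Fatou's lemma when $q=1$,
\begin{equation}
\label{eq:gamma}
\int_0^1\gamma_\ell(p)\,dp\le C/\ell .
\end{equation}

\begin{lem}
\label{lem:infl}
Let $\Phi=\Phi^{p,\rf}_\gL$ and $A=\{S\lra U\}$. Let $e$ be a bond with an
endpoint $v$ such that $Q=\gL_\ell(v)\subset\gL$. Assume that $Q$ is disjoint
from $S\cup U$, or contained in $S$, or contained in $U$. Then
$\Cov(1_A,\go_e)\le\gamma_\ell(p)$.
\end{lem}

\begin{proof}
By continuity we may assume $q>1$. Let $\tilde\Phi$ be the probability measure
proportional to $q^{1_A}\Phi$. Fix the bonds outside $\bbE_Q$, and let $\xi$ be
the boundary condition which they induce on $Q$. The conditional law of
$\tilde\Phi$ has a density with respect to $\Phi^{p,\rw}_Q$ which is
proportional to $q^{Y+1_A}$, where $Y=c^\xi-c^\rw+1$ is the number of clusters
of the whole configuration that meet $\partial Q$.

We claim that $Y+1_A$ is non-increasing in the bonds of $Q$. The function $Y$ is
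non-increasing. If $Q$ is contained in $S$ or in $U$, then $A$ does not depend
on these bonds. Otherwise, suppose that opening a bond of $Q$ makes $A$ occur.
This bond joins two distinct clusters, one meeting $S$ and one meeting $U$. Both
leave $Q$, hence both meet $\partial Q$, and $Y$ drops by one. This proves the
claim.

By the FKG inequality, $\tilde\Phi(\go_e)\le\Phi^{p,\rw}_Q(\go_e)$. Since also
$\Phi(\go_e)\ge\Phi^{p,\rf}_Q(\go_e)$, we get
\[
\Delta_\ell(p)\ge\tilde\Phi(\go_e)-\Phi(\go_e)
=\frac{(q-1)\Cov(1_A,\go_e)}{\Phi(q^{1_A})}\ge\frac{q-1}q\Cov(1_A,\go_e).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:boost}]
Let $\ell=\lfloor\sqrt{\rho/2}\rfloor$. For $0\le i\le\ell$, set
\[
G_i=\gL_{M+2\ell i},\quad S_i=S^{+2\ell i},\quad U_i=U^{+2\ell i},\quad
P_i(t)=\Phi^{t,\rf}_{G_i}(S_i\lra U_i).
\]
These probabilities are non-decreasing in $i$ and in $t$. Hence there is
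$i\in\{1,\dots,\ell\}$ such that $\int_0^1(P_i-P_{i-1})\,dt\le1/\ell$. Since
$2\ell^2\le\rho$, it is enough to bound $1-P_i(p+\delta)$, and we may assume
that $S_i$ and $U_i$ are disjoint.

Write $\Phi=\Phi^{t,\rf}_{G_i}$ and $A=\{S_i\lra U_i\}$. We show that for every
bond $e$ of $G_i$,
\begin{equation}
\label{eq:allinfl}
\Cov(1_A,\go_e)\le P_i(t)-P_{i-1}(t)+\gamma_\ell(t).
\end{equation}
If $e\notin\bbE_{G_{i-1}}$, then $\Phi(A\,|\,\go_e=0)\ge P_{i-1}$, and so
\[
\Cov(1_A,\go_e)=\Phi(\go_e=0)\big(\Phi(A)-\Phi(A\,|\,\go_e=0)\big)
\le P_i-P_{i-1}.
\]
If $e\in\bbE_{G_{i-1}}$, let $v$ be an endpoint of $e$, so that
$Q=\gL_\ell(v)\subset G_i$. When $Q$ meets $S_{i-1}\cup U_{i-1}$, it is
contained in $S_i$ or in $U_i$, and Lemma \ref{lem:infl} applies to $A$. When it
does not, the lemma applies to $A'=\{S_{i-1}\lra U_{i-1}\}\subset A$. In that
case $\Phi(A')\ge P_{i-1}$, and thus
\[
\Cov(1_A,\go_e)\le\Cov(1_{A'},\go_e)+\Phi(A\setminus A')
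\le\gamma_\ell+P_i-P_{i-1}.
\]
This proves \eqref{eq:allinfl}.

By \eqref{eq:gamma} and the choice of $i$, the right-hand side of
\eqref{eq:allinfl} has integral at most $C/\ell$. It is therefore at most
$\ell^{-1/2}$ outside a set of values of $t$ of measure
$C\ell^{-1/2}\le\delta/2$. By \eqref{eq:gg}, the non-decreasing function
$\log(P_i/(1-P_i))$ increases on $[p,p+\delta]$ by at least
$c\delta\log\ell\ge c_0\delta\gl$. Consequently
\[
1-P_i(p+\delta)\le e^{-c_0\delta\gl}/P_i(p)\le e^{-c_0\delta\gl}/P_0(p).
\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:block}}
\label{sub:double}

We fix $C_*=264/c_0$.

\medskip\noindent
{\bf Step 1.} We construct nested rectangles
\[
V_0=\{0\}\subset V_1=\gL_1\subset V_2\subset\dots\subset V_{a^*}=\gL_N .
\]
Starting from $r=1$, we pass from $\gL_r$ to $\gL_{r'}$, where
$r'=\min(2r,r+m,N)$, in $d$ stages, enlarging one coordinate direction at each
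stage. Thus $a^*\le1+d(\log_2m+N/m+2)\le\gl^5$. We claim that
\begin{equation}
\label{eq:hop}
\Phi^{p_4,\rf}_{3N}(x\lra V_a)\ge\gl^{-5}
\qquad\text{for all $a<a^*$ and $x\in V_{a+1}$.}
\end{equation}

For $a=0$ this follows from Corollary \ref{cor:short}. For $a\ge1$, write
$V_a=\prod_j\{-h_j,\dots,h_j\}$, and let $i$ be the direction which is enlarged
in $V_{a+1}$. We may assume that $x\notin V_a$ and, by symmetry, that its
coordinates are nonnegative. Then $k=x_i-h_i$ satisfies
$1\le k\le\min(m,h_1,\dots,h_d)$. It follows that the facet
\[
F=\big\{z:\ z_i=x_i-k,\quad x_j-k\le z_j\le x_j\ \text{ for }j\ne i\big\}
\]
is contained in $V_a$. The set $\partial\gL_k(x)$ is covered by $d2^d$ images of
$F$ under the symmetries of $\gL_N(x)$. By Proposition \ref{pro:osss}, $x$ is
connected to $F$ with probability at least $\gl^{-2}/(d2^d)$, which proves
\eqref{eq:hop}.

\medskip\noindent
{\bf Step 2.} Let $J=\lceil5\log_2\gl\rceil\le8\log\gl$ and $\delta=\gep/J$. Then
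$\delta\ge1/\gl$ and $c_0\delta\gl\ge33\log\gl$. For $0\le j\le J$, set
$\Psi_j=\Phi^{p_4+j\delta,\rf}_{3N+j\rho}$. We prove by induction on $j$ that
\begin{equation}
\label{eq:ind}
\Psi_j(x\lra V_b)\ge\gl^{-15}\qquad
\text{whenever $x\in V_a$ and $0\le a-b\le2^j$.}
\end{equation}
The case $j=0$ follows from \eqref{eq:hop}. Assume \eqref{eq:ind} for some
$j<J$, and let $x\in V_a$ with $0\le a-b\le2^{j+1}$. Choose $a'\in[b,a]$ within
distance $2^j$ of both $a$ and $b$. Inequality \eqref{eq:glue} with
$(O,A,B)=(\{x\},V_{a'},V_b)$ gives $\Psi_j(x\lra V_b)\ge\gl^{-32}$. By
Proposition \ref{pro:boost},
\[
\Psi_{j+1}\big(\gL_\rho(x)\lra V_b^{+\rho}\big)\ge1-\gl^{32}\gl^{-33}\ge1/2 .
\]

It remains to remove the two enlargements. By Corollary \ref{cor:short}, under
$\Psi_{j+1}$ each site of $\gL_\rho(x)$ is connected to $x$, and each site of
$V_b^{+\rho}$ is connected to $V_b$, with probability at least $\gl^{-5}$. We
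apply \eqref{eq:glue} first with $(O,A,B)=(V_b^{+\rho},\gL_\rho(x),\{x\})$ and
then with $(O,A,B)=(\{x\},V_b^{+\rho},V_b)$. This yields
\[
\Psi_{j+1}(x\lra V_b)\ge\gl^{-7}\,\Psi_{j+1}\big(x\lra V_b^{+\rho}\big)
\ge\tfrac12\gl^{-14}\ge\gl^{-15},
\]
which completes the induction.

\medskip\noindent
{\bf Step 3.} Since $2^J\ge a^*$, we obtain
$\Phi^{p_5,\rf}_{3N+J\rho}(x\lra0)\ge\gl^{-15}$ for all $x\in\gL_N$. We apply
Proposition \ref{pro:boost} once more, with increment $\gep$. As
$(J+1)\rho\le N$, the probability in Theorem \ref{thm:block} is at most
$\gl^{15}e^{-c_0\gep\gl}\le1/\gl$. \qed

\section{Slab percolation: second renormalization step}
\label{sec:second}

\subsection{Good bonds}

By Proposition \ref{pro:uniq}, we can fix $p_*\in[p_6,p_7]$ such that
$u(p_*)\le R^{-1/3}$. A coarse bond is a pair $\{v,w\}$ with $v\in N\bbZ^d$ and
$w=v+N\vec e_i$. Its block is $\gL_{4N}(v)$. We call it {\bf good} if
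$\gL_\rho(v)$ is connected to $\gL_\rho(w)$ inside the block and neither $\cT_v$
nor $\cT_w$ occurs. Otherwise it is {\bf bad}.

The state of a coarse bond is determined inside its block. By Theorem
\ref{thm:block}, at intensity $p_*$ and under any boundary condition on the
block, it is bad with probability at most
\[
\eta=1/\gl+2R^{-1/3}.
\]
Among any $k$ coarse bonds, at least $k/C$ have pairwise disjoint blocks.
Conditioning successively, we see that for any $k$ distinct coarse bonds whose
blocks lie in $\gL$,
\begin{equation}
\label{eq:peierls}
\Phi^{p_*,\rf}_\gL(\text{all $k$ of them are bad})\le\eta^{k/C}.
\end{equation}

Two good bonds with a common endpoint $v$ provide two open paths from
$\gL_\rho(v)$ to distance at least $N-\rho>2R$ from $v$. As $\cT_v$ does not
occur, these paths belong to the same cluster. Hence a path of good bonds from
$v$ to $v'$ implies that $\gL_\rho(v)\lra\gL_\rho(v')$ inside the union of their
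blocks.

\subsection{Proof of Theorem \ref{thm:main}}

Given a large $L$, take $N=\lfloor L/4\rfloor$. For $M$ large, consider the
square grid
\[
\mathbb G=\{0\}^{d-2}\times\big(N\bbZ\cap[-M+4N,M-4N]\big)^2 .
\]
The blocks of its bonds lie in $\cS_{L,M}$. If $0$ and $v\in\mathbb G$ are not
joined by good bonds of $\mathbb G$, then they are separated by a minimal cutset
of bad bonds. Such a cutset is dual to a circuit, or to a path with both ends on
the boundary of the square. If it has $k$ bonds, it lies within $Ck$ coarse
steps of $0$ or of $v$, so there are at most $Ck^23^k$ possibilities. Since
$\eta\to0$ as $N\to\infty$, \eqref{eq:peierls} gives, uniformly in $M$ and $v$,
\[
\Phi^{p_*,\rf}_{\cS_{L,M}}\big(\gL_\rho\nlra\gL_\rho(v)\big)
\le\sum_{k\ge1}Ck^23^k\eta^{k/C}\le\frac12 .
\]

Every $x\in\cS_{L,M}$ is within distance $5N$ of some $v\in\mathbb G$. We open
all the bonds of $\gL_\rho$, of $\gL_\rho(v)$ and of a shortest path from $v$ to
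$x$. Their number is bounded in terms of $L$, so the FKG inequality and finite
energy bound $\Phi^{p_*,\rf}_{\cS_{L,M}}(0\lra x)$ from below, uniformly in $M$
and $x$. Therefore
\[
\hat p_c(L)\le p_*\le p_c+7\gep\le p_c+C\,\frac{(\log\log L)^2}{\log L}.
\]
Together with $\hat p_c(L)\ge p_c$, this proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor:ST}}

Choose $N$ so large that $p_7\le p$ and that $3\eta^{1/C}\le1/2$, with the
constant $C$ of \eqref{eq:peierls}. By monotonicity, it is enough to work at
intensity $p_*$. Let $L=6N$, and consider the sites $v\in N\bbZ^d$ with
$|v_i|\le M-4N$ for $i<d$ and $|v_d|\le h+2N$. The blocks of the coarse bonds
between them lie in $\mathcal R$. Fixing the first $d-2$ coordinates splits these
sites into at least $(M/N)^{d-2}$ planar grids.

A path of good bonds from the bottom to the top of one of these grids yields an
open path between the hyperplanes $\{x_d=\pm h\}$. If the hyperplanes are not
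connected, then each grid is crossed horizontally by a dual path of bad bonds.
Such a path has at least $M/N$ steps and at most $C_aM$ possible starting
points, where $C_a$ depends on $a$. We apply \eqref{eq:peierls} to the union of
these paths. For large $M$, the probability is at most
\[
\Big(C_aM\sum_{k\ge M/N}2^{-k}\Big)^{(M/N)^{d-2}}\le\exp(-\tau M^{d-1}),
\]
for some $\tau>0$ depending on $N$. \qed

\end{document}
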